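\documentclass[english]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{mainquestion}{Question}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\ZZd}{{\mathbb{Z}^d}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Tcal}{\mathcal{T}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\ee}{\mathsf{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\one}{\mathbf{1}}
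\newcommand{\dev}{\operatorname{dev}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\define}[1]{\textbf{#1}}

\title[Quasicrystals at positive temperature]{Quasicrystals at positive temperature and\\ multidimensional Sturmian configurations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that translation-invariant nearest-neighbor interactions on a finite alphabet can produce quasicrystals at positive temperature in three dimensions. Given $d\geq3$, a totally irrational slope and $\varepsilon>0$, we construct a finite weighted set of Wang cubes with the following property. At all low temperatures, every equilibrium measure is carried by configurations which, after a letter-to-letter map, are Sturmian with that slope outside a set of density $\varepsilon$. No pure phase is periodic, and every equilibrium measure has an irrational Bragg peak. The same holds for cut and project configurations of any codimension. For a dense set of slopes no weights are needed, and the energy is just the number of mismatched faces. At zero temperature we obtain strongly irreducible subshifts of finite type all of whose measures of maximal entropy factor onto an irrational rotation.
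\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Quasicrystals are solids whose diffraction pattern has sharp peaks although their atoms are not arranged periodically. Soon after their discovery~\cite{SBGC}, Radin~\cite{Radin} proposed aperiodic sets of Wang tiles as microscopic models of non-periodic matter. These show that forces of finite range can impose non-periodic order at zero temperature. It has been asked ever since whether such forces, acting between finitely many kinds of particles in three-dimensional space, can maintain this order against thermal fluctuations, see~\cite{Miekisz,EM,EMZ}. We prove that they can.

The models are the following. A \define{Wang cube} is a tuple $t=(t^{+1},t^{-1},\dots,t^{+d},t^{-d})$ of colors, one for each face of a unit cube. A \define{weighted set of Wang cubes} is a finite set $\Tcal$ of cubes together with a function $a\colon\Tcal\to(0,\infty)$. Every configuration $x\in\Tcal^{\ZZd}$ is allowed, and $\ZZd$ acts by the shift $\sigma^n(x)_m=x_{n+m}$. The edge $\{n,n+e_i\}$ is a \define{mismatch} of $x$ if $x_n^{+i}\neq x_{n+e_i}^{-i}$. A probability measure on $\Tcal^\ZZd$ is a \define{Gibbs measure} at inverse temperature $\beta$ if, for every finite $\Lambda\subset\ZZd$, the conditional law of $x|_\Lambda$ given the rest of $x$ is proportional to
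\[
e^{-\beta\,\#\{\text{mismatches of $x$ meeting }\Lambda\}}\prod_{n\in\Lambda}a(x_n).
\]
At each temperature this is a bounded, translation-invariant, nearest-neighbor interaction on a full shift. A \define{pure phase} is an extreme point of the set of Gibbs measures. A measure is \define{periodic} if it is invariant under a subgroup of finite index of $\ZZd$. The shift-invariant Gibbs measures are the equilibrium measures, and they always exist. The question is therefore whether their pure phases can fail to be periodic.

The order which we shall produce is that of cut and project schemes. Let $\TT^k=\RR^k/\ZZ^k$. A \define{cut and project rule} $(\alpha,c)$ consists of
\begin{itemize}
\item a \define{slope} $\alpha=(\alpha_1,\dots,\alpha_d)\in(\TT^k)^d$ such that the points $n\cdot\alpha=\sum_in_i\alpha_i$, $n\in\ZZd$, are dense in $\TT^k$;
\item a map $c$ from $\TT^k$ to a finite alphabet $\Sigma$ whose set of discontinuities has measure zero.
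\end{itemize}
Each \define{intercept} $r\in\TT^k$ then determines a configuration
\[
s_{\alpha,r}(n)=c(r+n\cdot\alpha),\qquad n\in\ZZd.
\]
When $k=1$, the numbers $1,\alpha_1,\dots,\alpha_d$ are rationally independent with $\alpha_i\in[0,1)$, and $c(r)=\sum_i(\lfloor\alpha_i+r\rfloor-\lfloor r\rfloor)$, these are the \define{multidimensional Sturmian configurations} studied by Barbieri and Labb\'e~\cite{BL}.

Barbieri and Labb\'e showed that $s_{\alpha,0}$ can be modified at $d+1$ sites without any net change in the number of occurrences of any pattern. Such indistinguishable pairs came from Gibbs theory~\cite{BGMMT}: the modification costs no energy, whatever the interaction. As a consequence, no interaction of finite range on the Sturmian alphabet freezes into a Sturmian subshift (Proposition~\ref{prop:flips}). This suggests that one should try to obtain Sturmian order from entropy, as in the random tiling picture of quasicrystals~\cite{Henley}, and that is what we do.

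Let us recall what is known. Miekisz~\cite{Miekisz} found a nearest-neighbor model in which the periods of the phases grow without bound as the temperature decreases. Non-periodic Gibbs measures were obtained by van Enter and Miekisz~\cite{EM} for long-range interactions, and by van Enter, Miekisz and Zahradn\'ik~\cite{EMZ} for an exponentially decaying interaction on $\ZZ^3$. Sturmian ground states of interactions of infinite range appear in~\cite{EKM}. For finite range there is numerical evidence~\cite{LP,AR} and a physical theory of incommensurate phases~\cite{Bak}. Some aperiodic tile sets are also known to resist independent noise~\cite{DRS,GS}, which is not thermal noise.

The closest result that we know of was announced in lectures by S.~Taati. It is a model of finite range on $\ZZ^4$, some of whose Gibbs measures are perturbations of non-periodic tilings. It uses the fact that space-time diagrams of noisy cellular automata are Gibbs measures~\cite{GKLM}, a fact which also applies to the hierarchical automaton of G\'acs~\cite{Gacs}. To our knowledge, no interaction of finite range on a finite alphabet in dimension three has been proved to have an irrational Bragg peak at positive temperature, or to have no periodic pure phase.

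\subsection*{Main results}

An \define{intercept map} for $\alpha$ is a measurable map $\rho$ from a shift-invariant subset of $\Tcal^\ZZd$ to $\TT^k$ such that
\[
\rho(\sigma^nx)=\rho(x)+n\cdot\alpha,
\]
and such that neither its domain nor its value is affected by changing finitely many cubes. Densities are taken along the boxes $B_R=\{-R,\dots,R\}^d$. We write the coordinates of $\TT^k$ as superscripts, and put $\alpha^j=(\alpha_1^j,\dots,\alpha_d^j)\in\TT^d$ and $\ee(s)=\exp(2\pi\ii s)$. The \define{diffraction measure} of a function $m\colon\Tcal\to\CC$ under a shift-invariant measure $\mu$ is the measure $\nu$ on $\TT^d$ determined by
\[
\int m(x_n)\overline{m(x_0)}\,d\mu(x)=\int\ee(n\cdot\xi)\,d\nu(\xi),\qquad n\in\ZZd.
\]

\begin{maintheorem}\label{thm:A}
Let $d\geq3$, let $(\alpha,c)$ be a cut and project rule and let $\varepsilon>0$. There exist a weighted set of Wang cubes $(\Tcal,a)$, a map $f\colon\Tcal\to\Sigma$, functions $m_1,\dots,m_k$ from $\Tcal$ to the closed unit disc, and an intercept map $\rho$, such that the following hold for every sufficiently large $\beta$.
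\begin{enumerate}[(i)]
\item Under every periodic Gibbs measure, $\rho(x)$ is almost surely defined and is uniformly distributed on $\TT^k$. Almost surely, the set
\[
\{n\in\ZZd: f(x_n)\neq s_{\alpha,\rho(x)}(n)\}
\]
has upper density at most $\varepsilon$.
\item No pure phase is periodic.
\item Under every shift-invariant Gibbs measure, the diffraction measure of $m_j$ is the sum of an atom at $\alpha^j$, of mass at least $1-\varepsilon$, and an absolutely continuous measure.
\item There is a weak-$*$ continuous family $(\mu_r)_{r\in\TT^k}$ of distinct Gibbs measures with $\sigma^n\mu_r=\mu_{r+n\cdot\alpha}$, such that
\[
\mu_r\big(f(x_n)\neq s_{\alpha,r}(n)\big)\leq\varepsilon
\]
whenever $r+n\cdot\alpha$ is at distance more than $\varepsilon$ from the discontinuities of $c$.
\end{enumerate}
\end{maintheorem}

There are only countably many unweighted sets of Wang cubes, so weights are needed for most slopes. For a dense set of slopes they can be removed. We call $\alpha$ \define{Pythagorean} if $\ee(\alpha_i^j)\in\QQ(\ii)$ for all $i,j$. The \define{Wang shift} of $\Tcal$ is the set of configurations without mismatches. A subshift is \define{strongly irreducible} if there is a constant such that any two of its patterns, placed further apart than this constant, occur together in one of its configurations.

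\begin{maintheorem}\label{thm:B}
If $\alpha$ is Pythagorean, then Theorem~\ref{thm:A} holds with all weights equal to $1$. Moreover, the set of cubes can be chosen so that its Wang shift is strongly irreducible, and so that the conclusions of (i) and (iii) also hold for every measure of maximal entropy of the Wang shift.
\end{maintheorem}

By unique factorization in $\ZZ[\ii]$, the numbers $\varpi/\overline\varpi$ are multiplicatively independent when the Gaussian primes $\varpi$ lie over distinct split primes. Using $kd$ of them we get a Pythagorean slope whose coordinates are rationally independent with $1$. Its positive multiples have the same properties and are dense in $(\TT^k)^d$. For $d=3$ and $k=1$ one may take
\[
\ee(\alpha_1)=\frac{3+4\ii}{5},\qquad \ee(\alpha_2)=\frac{5+12\ii}{13},\qquad \ee(\alpha_3)=\frac{15+8\ii}{17}.
\]
We obtain the following two corollaries at once.

\begin{maincorollary}
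There is a finite set of three-dimensional Wang cubes such that, with the number of mismatches as energy, no pure phase is periodic at any sufficiently low positive temperature.
\end{maincorollary}

\begin{maincorollary}
For every $d\geq3$ there is a strongly irreducible $\ZZd$-subshift of finite type all of whose measures of maximal entropy have a totally irrational circle rotation as a factor.
\end{maincorollary}

Two limitations should be stated. First, the order is entropic. Our cubes also tile space periodically, and we do not claim that the error $\varepsilon$ vanishes with the temperature. Second, the interaction is finely tuned. The order persists over a whole interval of temperatures, but we do not prove that it survives arbitrary perturbations of the interaction.

The idea of the proof is as follows. If each site could carry a point $\theta_n\in\TT^k$, it would be easy to favor $\theta_{n+e_i}\approx\theta_n+\alpha_i$. Subtracting $n\cdot\alpha$ gives the XY model, which orders for $d\geq3$ by the theorem of Fr\"ohlich, Simon and Spencer~\cite{FSS}. The difficulty is the finite alphabet. Restricting $\theta_n$ to finitely many values destroys the rotation symmetry, while rounding it leads to an interaction of infinite range~\cite{EKO}. We do not store $\theta_n$ at all. The faces of a cube display a bounded number of noisy observations of it, and the weight of the cube is their probability when $\theta_n$ is uniform. The resulting finite model has an exact, hidden, rotation symmetry.

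It is important to bound the total number of observations on a cube, and not on each face separately, because this preserves Gaussian domination. Infrared bounds under a constraint of this kind go back to Salmhofer and Seiler~\cite{SS}, see also Taggi~\cite{Taggi}. The coupling with hidden variables is in the style of Edwards and Sokal~\cite{ES}. We pass from finite volume to all equilibrium measures by an entropy argument, related to the one used by Biskup and Koteck\'y~\cite{BK} for chessboard estimates. Replacing rational weights by multiplicities is a device of Burton and Steif~\cite{BS} and H\"aggstr\"om~\cite{Haggstrom}.

\subsection*{Open questions}

Theorem~\ref{thm:A} describes all equilibrium measures, but it does not count them.

\begin{mainquestion}
Is the equilibrium measure of our model unique, and is each $\mu_r$ a pure phase?
\end{mainquestion}

Our weights depend continuously on the slope, so the slope moves when the interaction is perturbed. One expects it to lock at rational values on small sets of parameters~\cite{Bak}.

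\begin{mainquestion}
Is there a set of positive Lebesgue measure of nearest-neighbor interactions on $\ZZ^3$, over some finite alphabet, which have no periodic pure phase?
\end{mainquestion}

The hypothesis $d\geq3$ enters only through the convergence of one integral, but the Mermin--Wagner phenomenon indicates that the plane needs a different mechanism.

\begin{mainquestion}
Is there an interaction of finite range on $\ZZ^2$, over a finite alphabet, all of whose equilibrium measures have an irrational eigenvalue?
\end{mainquestion}

\textbf{Structure of the article}. Section~\ref{sec:prelim} recalls facts on Gibbs measures and draws a consequence of indistinguishability. The cubes are constructed in Section~\ref{sec:cubes}. In Section~\ref{sec:torus} we prove two estimates in finite volume, and in Section~\ref{sec:order} we deduce long-range order for all equilibrium measures. Theorems~\ref{thm:A} and~\ref{thm:B} are proved in Sections~\ref{sec:A} and~\ref{sec:B}.

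\section{Preliminaries}\label{sec:prelim}

\subsection{Gibbs measures}

We use the following standard facts on interactions of finite range over a finite alphabet, see~\cite[Chapters 4, 5, 7 and 14]{Georgii}.
\begin{enumerate}[(G1)]
\item The set of Gibbs measures is convex, weak-$*$ closed and invariant under the shift.
\item A Gibbs measure is a pure phase if and only if its tail $\sigma$-algebra is trivial. The conditional measures of a Gibbs measure given a tail-measurable variable are almost surely Gibbs measures.
\item Almost every ergodic component of a shift-invariant Gibbs measure is a Gibbs measure.
\end{enumerate}
We write $h(\mu)$ for the entropy per site of a shift-invariant measure. For probability measures $P',P$ on a finite set, $H(P'\,|\,P)$ is the relative entropy. By Jensen's inequality, every real function $\Psi$ satisfies
\begin{equation}\label{eq:entropy}
\int\Psi\,dP'\leq H(P'\,|\,P)+\log\int e^\Psi\,dP.
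\end{equation}

\subsection{Flips and residual entropy}

The next proposition motivates the construction and is not used in the proofs of the theorems.

\begin{proposition}\label{prop:flips}
Let $\nu_\alpha$ be the law of the Sturmian configuration $s_{\alpha,r}$ with $r$ uniform. For an interaction of finite range on $\{0,\dots,d\}^\ZZd$, no sequence of equilibrium measures at inverse temperatures $\beta\to\infty$ converges to $\nu_\alpha$.
\end{proposition}

\begin{proof}
The energy per site of a shift-invariant measure depends only on its marginal on some nonempty finite set $S$. Let $F=\{0,-e_1,\dots,-e_d\}$ and $U=F-S+S$. By~\cite[Section 4]{BL}, there is a configuration $s'$ which differs from $s_{\alpha,0}$ exactly on $F$, and in which each pattern of support $S$ occurs at as many positions of $F-S$ as in $s_{\alpha,0}$.

Choose an interval $I=[0,\eta)$ so short that $s_{\alpha,r}|_U=s_{\alpha,0}|_U$ for $r\in I$, and that $I\cap(I+n\cdot\alpha)=\varnothing$ for all nonzero $n\in U-U$. Sample $r$ uniformly. For each $n$ with $r+n\cdot\alpha\in I$, independently with probability $1/2$, replace the pattern of $s_{\alpha,r}$ on $n+U$ by $s'|_U$. The sets $n+U$ are disjoint, and each replacement only permutes the patterns of support $S$ at the positions $n+F-S$. The resulting shift-invariant measure $\nu'$ thus has the same energy as $\nu_\alpha$, and $h(\nu')\geq\eta\log2$.

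Suppose that equilibrium measures $\mu_\beta$ converge to $\nu_\alpha$. Then $\nu_\alpha$ minimizes the energy, and so does $\nu'$. The variational principle gives $h(\mu_\beta)\geq h(\nu')$. Since entropy is upper semicontinuous, this contradicts $h(\nu_\alpha)=0$.
\end{proof}

\section{Wang cubes with a hidden intercept}\label{sec:cubes}

\subsection{The cubes}

Fix $d\geq3$, $k\geq1$, a slope $\alpha$ and $\delta\in(0,1)$. Put
\[
D(\xi)=\sum_{i=1}^d2(1-\cos2\pi\xi_i),\qquad I_d=\int_{\TT^d}\frac{d\xi}{D(\xi)}.
\]
The integral is finite because $d\geq3$. We choose an integer $J\geq 4I_d/\delta$ and set $\lambda=16k^2J$. We then choose an integer $N\geq2$ such that
\begin{equation}\label{eq:N}
4^d\sum_{l\geq N-1}\frac{(8dk\lambda)^l}{l!}\leq\frac\delta2,
\end{equation}
and we set $\beta_0=\log\big(1+N!\,e^{64k^3J}\big)$. Until the end of Section~\ref{sec:order} we fix $\beta\in[\beta_0,\infty]$. The value $\beta=\infty$ means that mismatches are forbidden.

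For $\theta\in\TT^k$ let $u(\theta)=(\ee(\theta^1),\dots,\ee(\theta^k))$. We regard it as a vector of $\CC^k=\RR^{2k}$, with the real scalar product. A \define{mark} is a pair $(j,\zeta)$ with $1\leq j\leq k$ and $\zeta\in\{1,\ii,-1,-\ii\}$. To each of the $4k$ marks we attach the function
\[
p_{j,\zeta}(\theta)=\frac{1+\Re\big(\overline\zeta\,\ee(\theta^j)\big)}{4k}\in[0,1].
\]
Summing over $\zeta$ and then over $j$ gives
\begin{equation}\label{eq:marks}
\sum_{j,\zeta}p_{j,\zeta}(\theta)=1,\qquad
\lambda\sum_{j,\zeta}p_{j,\zeta}(\theta)\,p_{j,\zeta}(\theta')=4kJ+2J\,u(\theta)\cdot u(\theta').
\end{equation}
The second sum depends only on $\theta-\theta'$. This is the hidden symmetry.

A \define{color} $w$ is a word of $l\leq N$ marks together with a serial number between $1$ and $N!\,\lambda^l/l!$. We write $|w|=l$, and $p_w$ for the product of the functions attached to its marks. We fix one color of length $0$ and call it \define{blank}.

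\begin{definition}
The set $\Tcal$ consists of all $2d$-tuples $t$ of colors whose total length $|t|=\sum_i(|t^{+i}|+|t^{-i}|)$ is at most $N$. The \define{likelihood} and the \define{weight} of $t\in\Tcal$ are
\begin{equation}\label{eq:weight}
\ell_t(\theta)=\prod_{i=1}^dp_{t^{+i}}(\theta+\alpha_i)\,p_{t^{-i}}(\theta),\qquad a(t)=\int_{\TT^k}\ell_t(\theta)\,d\theta.
\end{equation}
For $1\leq j\leq k$ we put
\[
m_j(t)=\frac{\one_{\{|t|<N\}}}{a(t)}\int_{\TT^k}\ee(\theta^j)\,\ell_t(\theta)\,d\theta.
\]
\end{definition}

Each factor of $\ell_t$ is positive almost everywhere, so $0<a(t)\leq1$ and $|m_j(t)|\leq1$. By compactness, the weights are bounded away from $0$ uniformly in $\alpha\in(\TT^k)^d$. If a color of a cube is replaced by a color of length $0$, the result is again in $\Tcal$ and its weight is at least as large.

\subsection{A reference measure in finite volume}

Let $L\geq4$ be even, $\Lambda=\{0,\dots,L-1\}^d$ and $\Lambda^\circ=\{1,\dots,L-2\}^d$. We give $\Lambda$ the edges of the discrete torus $(\ZZ/L\ZZ)^d$. As $L\alpha_i$ need not vanish, we correct the slope at the boundary. For $n\in\Lambda$, let $\ell_{n,t}$ and $a_n(t)$ be defined by~\eqref{eq:weight}, with $\alpha_i$ replaced by $-(L-1)\alpha_i$ for those $i$ such that $n_i=L-1$. Thus $a_n=a$ for $n\in\Lambda^\circ$. Define a probability measure on $\Tcal^\Lambda$ by
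\[
\PP_L(x)=\frac1{Z_L}\,e^{-\beta\,\#\{\text{mismatches of $x$ on the torus}\}}\prod_{n\in\Lambda}a_n(x_n),
\]
and write $\EE_L$ for its expectation.

We keep track of the constraint $|t|\leq N$ with nilpotent variables. Consider the real commutative algebra of polynomials in variables $(z_n)_{n\in\Lambda}$, subject to the relations $z_n^{N+1}=0$, whose coefficients are continuous functions of $(\varphi_n)_{n\in\Lambda}\in(\TT^k)^\Lambda$. It is a Banach algebra for the sum of the uniform norms of the coefficients. Let $\tau$ be the linear functional which adds up the integrals of the coefficients of all nonzero monomials. It is multiplicative on products of elements that involve disjoint sets of sites. Put $v_n=z_nu(\varphi_n)$, and for an edge $\{n,n'\}$ put
\begin{equation}\label{eq:K}
K_{nn'}=(1-e^{-\beta})\,N!\,e^{4kJz_nz_{n'}+2Jv_n\cdot v_{n'}}+e^{-\beta}\,(N!)^2\,e^{\lambda z_n+\lambda z_{n'}}.
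\end{equation}

We now fix $j\in\{1,\dots,k\}$ and identify $\CC$ with the $j$-th coordinate of $\CC^k$, so that $g\cdot u(\theta)=\Re(\overline g\,\ee(\theta^j))$ for $g\in\CC$. Let $\chi(n)=\ee(n\cdot\alpha^j)$, and for $t\in\Tcal$ let
\[
F_t(g)=\frac1{a(t)}\int_{\TT^k}\ell_t(\theta)\sum_{l=0}^{N-|t|}\frac{(g\cdot u(\theta))^l}{l!}\,d\theta.
\]
Note that $F_t(0)=1$, and that $F_t(g)>0$ when $|g|\leq1/2$.

\begin{lemma}\label{lem:expansion}
If $g\colon\Lambda\to\CC$ vanishes outside $\Lambda^\circ$, then
\[
Z_L\,\EE_L\Big[\prod_{n\in\Lambda}F_{x_n}\big(\chi(n)g_n\big)\Big]=\tau\Big(\prod_{n\in\Lambda}e^{g_n\cdot v_n}\prod_{\{n,n'\}}K_{nn'}\Big).
\]
\end{lemma}

\begin{proof}
On the left, write the factor $a_n(x_n)F_{x_n}(\chi(n)g_n)$ as an integral over a variable $\theta_n$, and substitute $\theta_n=\varphi_n+n\cdot\alpha$. Then $(\chi(n)g_n)\cdot u(\theta_n)=g_n\cdot u(\varphi_n)$.

Let the $2d$ colors at $n$ vary freely, attach a factor $z_n^{|w|}$ to each such color $w$, and replace the truncated exponential by $e^{g_n\cdot v_n}$. Applying $\tau$ gives back the left-hand side, because the relation $z_n^{N+1}=0$ removes exactly the terms with $|x_n|+l>N$.

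The sum over colors now factorizes over the edges. For the edge from $n$ to $n'=n+e_i$ on the torus, let $\theta$ be $\theta_n$ plus the slope used at $n$ in direction $i$, and let $\theta'=\theta_{n'}$. The correction at the boundary ensures that $\theta-\theta'=\varphi_n-\varphi_{n'}$ for every edge. The factor of this edge is
\[
\sum_{w,w'}z_n^{|w|}p_w(\theta)\,z_{n'}^{|w'|}p_{w'}(\theta')\big((1-e^{-\beta})\one_{\{w=w'\}}+e^{-\beta}\big).
\]
A word of length $l$ comes with $N!\,\lambda^l/l!$ serial numbers, so by~\eqref{eq:marks} this sum equals $K_{nn'}$.
\end{proof}

\section{Two estimates in finite volume}\label{sec:torus}

\subsection{Gaussian domination}

Let us call an element involving two sites \define{positive} if it has the form $\sum_sf_s(z,\varphi)f_s(z',\varphi')$, where the $f_s$ are real one-site elements with $\sum_s\|f_s\|^2<\infty$. Sums, products and nonnegative multiples of positive elements are positive. So is the image of a positive element under an entire function with nonnegative Taylor coefficients.

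\begin{lemma}\label{lem:positive}
The element $G_{nn'}=e^{-Jv_n\cdot v_{n'}}K_{nn'}$ is positive.
\end{lemma}

\begin{proof}
The elements $X=4kJ(z_n-4k)(z_{n'}-4k)$ and $V=Jv_n\cdot v_{n'}$ are positive, and
\[
4kJz_nz_{n'}=X+\lambda z_n+\lambda z_{n'}-64k^3J.
\]
Let $A=(1-e^{-\beta})N!\,e^{-64k^3J}$ and $B=e^{-\beta}(N!)^2$. The condition $\beta\geq\beta_0$ says that $A\geq B$. By~\eqref{eq:K},
\[
G_{nn'}=e^{\lambda z_n}e^{\lambda z_{n'}}\big(Ae^Xe^V+Be^{-V}\big)
=e^{\lambda z_n}e^{\lambda z_{n'}}\big(A(e^X-1)e^V+(A-B)e^V+2B\cosh V\big),
\]
which is positive.
\end{proof}

For a complex function $\psi$ on the torus, or a finitely supported one on $\ZZd$, put
\[
\Delta\psi_n=\sum_{n'\sim n}(\psi_n-\psi_{n'}),\qquad\Ecal(\psi)=\sum_{\{n,n'\}}|\psi_n-\psi_{n'}|^2.
\]
For finitely supported $\psi\colon\ZZd\to\CC$, let $U_\psi$ consist of the sites of its support and their neighbors. Define a function of $x|_{U_\psi}$ by
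\[
Y_\psi(x)=e^{-J\Ecal(\psi)/2}\prod_nF_{x_n}\big(J\chi(n)\Delta\psi_n\big).
\]

\begin{proposition}\label{prop:gauss}
If $U_\psi\subset\Lambda^\circ$, then $\EE_L[Y_\psi]\leq1$.
\end{proposition}

\begin{proof}
We follow the reflection argument for Gaussian domination, see~\cite{FSS,Biskup}. The functional $\tau$ is not given by a positive measure, but this is not needed. For any $\psi\colon\Lambda\to\CC$ put
\[
W(\psi)=\tau\Big(\prod_ne^{dJ|v_n|^2}\prod_{\{n,n'\}}e^{-\frac J2|(v_n-\psi_n)-(v_{n'}-\psi_{n'})|^2}\,G_{nn'}\Big),
\]
where $|v|^2$ stands for $v\cdot v$. Expanding the squares gives
\[
W(\psi)=e^{-J\Ecal(\psi)/2}\;\tau\Big(\prod_ne^{J\Delta\psi_n\cdot v_n}\prod_{\{n,n'\}}K_{nn'}\Big).
\]
By Lemma~\ref{lem:expansion}, we have $W(\psi)=Z_L$ if $\psi$ is constant, and $W(\psi)=Z_L\,\EE_L[Y_\psi]$ if $U_\psi\subset\Lambda^\circ$. It thus suffices to prove that $|W(\psi)|\leq Z_L$ for every $\psi$.

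Cut the torus into two halves $\Lambda_+$ and $\Lambda_-$ along two opposite hyperplanes which bisect edges. The halves are exchanged by a reflection $\iota$, and each cut edge joins a site $n\in\Lambda_+$ to $n'=\iota(n)$. The factor of such an edge is
\[
e^{-\frac J2|v_n-\psi_n|^2}\;e^{J(v_n-\psi_n)\cdot(v_{n'}-\psi_{n'})}\,G_{nn'}\;e^{-\frac J2|v_{n'}-\psi_{n'}|^2}.
\]
Expand the middle exponential in a power series, and expand $G_{nn'}$ by Lemma~\ref{lem:positive}. Each resulting term is an expression in $(z_n,\varphi_n,\psi_n)$ times the same expression in $(z_{n'},\varphi_{n'},\psi_{n'})$. Since $\tau$ factorizes over the two halves, we get an absolutely convergent sum
\[
W(\psi)=\sum_sA_s\big(\psi|_{\Lambda_+}\big)\,A_s\big((\psi\circ\iota)|_{\Lambda_+}\big)
\]
with real functions $A_s$. Let $\psi^\pm$ be the $\iota$-invariant function which agrees with $\psi$ on $\Lambda_\pm$. The Cauchy--Schwarz inequality gives
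\begin{equation}\label{eq:CS}
W(\psi)^2\leq W(\psi^+)\,W(\psi^-).
\end{equation}

Fix a nonempty finite subset of $\CC$, and consider the functions on $\Lambda$ with values in it. Among those which maximize $|W|$, choose $\psi$ with the fewest edges $\{n,n'\}$ such that $\psi_n\neq\psi_{n'}$. Suppose that there is such an edge, and cut through it. The maximum is at least $Z_L>0$, so~\eqref{eq:CS} shows that $\psi^+$ and $\psi^-$ are both maximizers. One of them has fewer such edges than $\psi$, a contradiction. Hence $\psi$ is constant, and the maximum is $Z_L$.
\end{proof}

\subsection{Full cubes are rare}

We say that a cube $t$ is \define{full} if $|t|\geq N-1$.

\begin{lemma}\label{lem:full}
Let $S\subset\Lambda$. Suppose that the sets formed by a site of $S$ and its neighbors are pairwise disjoint and contained in $\Lambda^\circ$. Then
\[
\PP_L(x_n\text{ is full for all }n\in S)\leq(\delta/2)^{\#S}.
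\]
\end{lemma}

\begin{proof}
Let $x$ belong to this event. For every $n\in S$, replace each color of $x_n$ by any of the $N!$ colors of length $0$. If the old color matched the adjacent face of the neighboring cube, give the new color to that face too. This produces $(N!)^{2d\,\#S}$ distinct configurations $x'$. No weight decreases and no mismatch is created, so $\PP_L(x')\geq\PP_L(x)$.

Conversely, $x$ is determined by $x'$, by the cubes $x_n$ for $n\in S$, and by the sets of their faces which were matched. There are $4^d$ sets of faces of a cube. There are $N!\,(4k\lambda)^l/l!$ colors of length $l$, and hence $(N!)^{2d}(8dk\lambda)^l/l!$ cubes of length $l\leq N$. By~\eqref{eq:N}, each $x'$ therefore arises from at most $\big((N!)^{2d}\delta/2\big)^{\#S}$ configurations $x$. Summing over the pairs $(x,x')$ gives the result.
\end{proof}

\section{Long-range order in every equilibrium measure}\label{sec:order}

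\subsection{From finite to infinite volume}

We need the two estimates for all equilibrium measures, and not only for limits of the measures $\PP_L$. The following notion covers both positive and zero temperature.

\begin{definition}
A shift-invariant probability measure $\mu$ on $\Tcal^\ZZd$ is \define{admissible} if there are probability measures $\mu_L$ on $\Tcal^\Lambda$, with the same marginal as $\mu$ on $\Lambda^\circ$, such that $H(\mu_L\,|\,\PP_L)=o(L^d)$.
\end{definition}

\begin{lemma}\label{lem:admissible}
If $\beta<\infty$, every shift-invariant Gibbs measure is admissible.
\end{lemma}

\begin{proof}
Let $\mu_L$ be the marginal of $\mu$ on $\Lambda$. It is an average of Gibbs distributions in $\Lambda$ with various boundary conditions. Their unnormalized weights differ from those of $\PP_L$ by $O(L^{d-1})$ factors, each uniformly bounded above and away from $0$. Hence $\mu_L\leq e^{O(L^{d-1})}\PP_L$, and $H(\mu_L\,|\,\PP_L)=O(L^{d-1})$.
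\end{proof}

\begin{lemma}\label{lem:transfer}
Let $Y\geq0$ be a function of $x|_U$, with $U\subset\ZZd$ finite, and let $R\geq1$ be an integer. Put $S_L=\{n\in R\ZZd:n+U\subset\Lambda^\circ\}$. Suppose that
\[
\EE_L\Big[\prod_{n\in S}Y\circ\sigma^n\Big]\leq1\qquad\text{for all $L$ and all }S\subset S_L.
\]
Then $\int Y\,d\mu\leq1$ for every admissible $\mu$.
\end{lemma}

\begin{proof}
Let $0<q<1$. Choose $S$ at random, keeping each point of $S_L$ independently with probability $q$. Averaging the hypothesis gives
\[
\EE_L\Big[\prod_{n\in S_L}(1-q+q\,Y\circ\sigma^n)\Big]\leq1.
\]
Apply~\eqref{eq:entropy} to the logarithm of this product. Since $\mu$ is shift-invariant,
\[
\#S_L\int\log(1-q+qY)\,d\mu\leq H(\mu_L\,|\,\PP_L)=o(L^d).
\]
As $\#S_L\sim(L/R)^d$, the integral is at most $0$. Divide it by $q$ and let $q\to0$.
\end{proof}

\begin{lemma}\label{lem:infinite}
Let $\mu$ be admissible. Then $\mu(x_0\text{ is full})\leq\delta/2$, and $\int Y_\psi\,d\mu\leq1$ for every finitely supported $\psi$ with $J\max_n|\Delta\psi_n|\leq1/2$.
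\end{lemma}

\begin{proof}
For the first claim, apply Lemmas~\ref{lem:full} and~\ref{lem:transfer} with $Y=(2/\delta)\one_{\{x_0\text{ is full}\}}$, with $U$ the set formed by $0$ and its neighbors, and with $R=3$.

For the second, the bound on $\Delta\psi$ gives $Y_\psi>0$. We have $Y_\psi\circ\sigma^n=Y_{\psi^{(n)}}$, where $\psi^{(n)}_{n'}=\overline{\chi(n)}\,\psi_{n'-n}$. Choose $R$ so large that the sets $n+U_\psi$, $n\in R\ZZd$, are disjoint. For finite $S\subset R\ZZd$ we then have
\[
\prod_{n\in S}Y_\psi\circ\sigma^n=Y_{\sum_{n\in S}\psi^{(n)}}.
\]
So Proposition~\ref{prop:gauss} provides the hypothesis of Lemma~\ref{lem:transfer}, with $U=U_\psi$.
\end{proof}

\subsection{The Bragg peak}

\begin{proposition}\label{prop:bragg}
Let $\mu$ be admissible. The diffraction measure $\nu$ of $m_j$ is absolutely continuous on $\TT^d\setminus\{\alpha^j\}$, and $\nu(\{\alpha^j\})\geq1-\delta$.
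\end{proposition}

\begin{proof}
Write $m=m_j$. By the definition of $F_t$,
\[
F_t(g)=1+\Re\big(\overline g\,m(t)\big)+\tfrac12Q_t(g)+O(|g|^3),
\]
where $Q_t$ is a real quadratic form on $\CC$ such that $Q_t(g)+Q_t(\ii g)=|g|^2\,\one_{\{t\text{ is not full}\}}$. Let
\[
\gamma=\int|m(x_0)|^2\,d\mu-\mu(x_0\text{ is not full}).
\]
Take a finitely supported $\psi$ and put $g_n=J\chi(n)\Delta\psi_n$. For small real $s$, we add the Taylor expansions of $Y_{s\zeta\psi}$ over $\zeta\in\{1,\ii,-1,-\ii\}$. The linear terms cancel, and we find
\[
\sum_\zeta\int Y_{s\zeta\psi}\,d\mu=4+s^2\Big(\int\Big|\sum_n\overline{g_n}\,m(x_n)\Big|^2d\mu-\gamma\sum_n|g_n|^2-2J\Ecal(\psi)\Big)+O(s^3).
\]
The left-hand side is at most $4$ by Lemma~\ref{lem:infinite}, so the coefficient of $s^2$ is at most $0$.

Put $D_j(\xi)=D(\xi-\alpha^j)$ and $P(\xi)=\sum_n\overline{\psi_n}\,\ee(n\cdot(\xi-\alpha^j))$. Then $\sum_n\overline{g_n}\,\ee(n\cdot\xi)=JD_j(\xi)P(\xi)$ and $\Ecal(\psi)=\int D_j|P|^2\,d\xi$. Our inequality becomes
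\[
\int|P|^2D_j^2\,d\nu\leq\int|P|^2\Big(\frac{2D_j}J+\gamma D_j^2\Big)\,d\xi.
\]
Here $P$ is an arbitrary trigonometric polynomial, and the functions $|P|^2$ approximate every nonnegative continuous function uniformly. Since $D_j$ vanishes only at $\alpha^j$, we obtain
\[
d\nu\leq\Big(\frac2{JD_j}+\gamma\Big)\,d\xi\qquad\text{on }\TT^d\setminus\{\alpha^j\}.
\]
This proves the first claim. The total mass of $\nu$ is $\int|m(x_0)|^2\,d\mu$, so
\[
\nu(\{\alpha^j\})\geq\int|m(x_0)|^2\,d\mu-\gamma-\frac{2I_d}J=\mu(x_0\text{ is not full})-\frac{2I_d}J\geq1-\delta.\qedhere
\]
\end{proof}

\subsection{The intercept map}

For $x\in\Tcal^\ZZd$ and $1\leq j\leq k$, let
\[
\Phi_j(x)=\lim_{R\to\infty}\frac1{\#B_R}\sum_{n\in B_R}\ee(-n\cdot\alpha^j)\,m_j(x_n)
\]
whenever the limit exists. We have $\Phi_j(\sigma^nx)=\ee(n\cdot\alpha^j)\Phi_j(x)$. If all the $\Phi_j(x)$ exist and are nonzero, we define $\rho(x)\in\TT^k$ by
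\[
\Phi_j(x)=|\Phi_j(x)|\,\ee(\rho(x)^j).
\]
Then $\rho$ is an intercept map. In particular it is tail-measurable.

\begin{lemma}\label{lem:Phi}
If $\mu$ is admissible and ergodic, then almost surely each $\Phi_j(x)$ exists and satisfies $|\Phi_j(x)|\geq1-\delta$.
\end{lemma}

\begin{proof}
The limit exists almost surely by the pointwise ergodic theorem, applied to the function $(x,r)\mapsto\ee(-r^j)m_j(x_0)$ on the product of the shift with the rotation of $\TT^k$. By dominated convergence, $\int|\Phi_j|^2\,d\mu=\nu(\{\alpha^j\})$, which is at least $1-\delta$. The function $|\Phi_j|$ is shift-invariant, hence almost surely constant.
\end{proof}

\section{Equilibrium measures are almost Sturmian}\label{sec:A}

We now prove Theorem~\ref{thm:A}. We use the maximum distance on $\TT^k$.

\subsection{Choice of the parameters}

The set of discontinuities of $c$ is closed and has measure zero. Choose $0<\eta<\min(\varepsilon,1/4)$ such that its closed $\eta$-neighborhood $E$ has measure at most $\varepsilon/2$. Then choose $\delta\in(0,1)$ such that
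\begin{equation}\label{eq:delta}
\frac{k\delta}{1-\cos2\pi\eta}\leq\frac\varepsilon2.
\end{equation}
In particular $\delta\leq\varepsilon$. Let $(\Tcal,a)$, $m_j$ and $\rho$ be as constructed above, and let $\beta_0\leq\beta<\infty$.

For $t\in\Tcal$ choose $\vartheta(t)\in\TT^k$ with $m_j(t)=|m_j(t)|\,\ee(\vartheta(t)^j)$ for all $j$, and put $f(t)=c(\vartheta(t))$. We measure the deviation of a cube from a point $r\in\TT^k$ by
\[
\dev(t,r)=\sum_{j=1}^k\Big(1-\Re\big(\ee(-r^j)\,m_j(t)\big)\Big),
\]
a sum of nonnegative terms. If $r\notin E$, then $c$ is constant on the closed ball of radius $\eta$ around $r$. Therefore
\begin{equation}\label{eq:decode}
r\notin E\ \text{ and }\ f(t)\neq c(r)\quad\Longrightarrow\quad\dev(t,r)\geq1-\cos2\pi\eta.
\end{equation}

\subsection{Periodic Gibbs measures}

\begin{proof}[Proof of Theorem~\ref{thm:A}, parts (i)--(iii)]
Part (iii) follows from Lemma~\ref{lem:admissible} and Proposition~\ref{prop:bragg}.

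Let $\mu$ be a periodic Gibbs measure. It is absolutely continuous with respect to the average of its finitely many translates, which is a shift-invariant Gibbs measure. By (G3) and Lemmas~\ref{lem:admissible} and~\ref{lem:Phi}, $\mu$-almost every $x$ satisfies $|\Phi_j(x)|\geq1-\delta$ for all $j$. For such $x$ the intercept $\rho(x)$ is defined, and
\[
\lim_{R\to\infty}\frac1{\#B_R}\sum_{n\in B_R}\dev\big(x_n,\rho(x)+n\cdot\alpha\big)=\sum_{j=1}^k\big(1-|\Phi_j(x)|\big)\leq k\delta.
\]
Every orbit of the rotation is equidistributed and $E$ is closed, so the sites with $\rho(x)+n\cdot\alpha\in E$ have upper density at most $\varepsilon/2$. By~\eqref{eq:delta} and~\eqref{eq:decode}, the other sites with $f(x_n)\neq s_{\alpha,\rho(x)}(n)$ also have upper density at most $\varepsilon/2$.

The law of $\rho$ under $\mu$ is invariant under translation by $n\cdot\alpha$ for all $n$ in a subgroup of finite index. These points are dense because $\TT^k$ is connected, so the law is uniform. This proves (i). As $\rho$ is tail-measurable and not almost surely constant, $\mu$ is not a pure phase by (G2). This proves (ii).
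\end{proof}

\subsection{A torus of quasiperiodic Gibbs measures}

\begin{proof}[Proof of Theorem~\ref{thm:A}, part (iv)]
We restore the hidden variables. On the torus $\Lambda$, sample cubes $x_n$, points $\theta_n\in\TT^k$ and edge variables $\omega_e\in\{0,1\}$ with density proportional to
\[
\prod_n\ell_{n,x_n}(\theta_n)\prod_{e:\,\omega_e=0}e^{-\beta}\prod_{e:\,\omega_e=1}(1-e^{-\beta})\one_{\{e\text{ is not a mismatch}\}}.
\]
The law of $x$ is $\PP_L$. Let $y$ consist of $\theta$, $\omega$ and the lengths of the colors of all faces. For $r\in\TT^k$, write $y+r$ for the result of adding $r$ to every $\theta_n$. Away from the boundary, the following hold.
\begin{enumerate}[(a)]
\item Given $x$, the $\theta_n$ are independent, with densities $\ell_{x_n}/a(x_n)$.
\item For every $r$, the variables $y$ and $y+r$ have the same law. This follows from~\eqref{eq:marks} by summing over the marks.
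\item Given $y$, the pairs of colors on different edges are independent. The law of each pair is a continuous function of the coordinates of $y$ at that edge and its endpoints.
\end{enumerate}
To see (c), consider $e=\{n,n+e_i\}$. If $\omega_e=0$, the marks on its two faces are independent, with laws $p(\theta_n+\alpha_i)$ and $p(\theta_{n+e_i})$ respectively. If $\omega_e=1$, the two colors are equal, and their marks are independent with law proportional to $p(\theta_n+\alpha_i)\,p(\theta_{n+e_i})$. The normalizing sum is at least $1/(8k)$ by~\eqref{eq:marks}. In both cases the serial numbers are uniform.

Move the origin to a uniformly chosen site of $\Lambda$, and take a weak-$*$ limit along a subsequence of $L\to\infty$. Properties (a), (b), (c) and the Gibbs property of $x$ are identities between integrals of continuous local functions, so they pass to the limit. We get a shift-invariant law on $\ZZd$ with all these properties. We write $\EE$ for its expectation.

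Let $S_n^j=\one_{\{|x_n|<N\}}\ee(\theta_n^j)$, which is a function of $y$. By (a), given $x$ the variables $(S_n^j)_n$ are independent with means $m_j(x_n)$. The strong law of large numbers shows that, almost surely,
\[
\Phi_j(x)=\lim_{R\to\infty}\frac1{\#B_R}\sum_{n\in B_R}\ee(-n\cdot\alpha^j)\,S_n^j.
\]
Thus $\rho(x)$ agrees almost surely with a function $\rho(y)$ which satisfies $\rho(y+r)=\rho(y)+r$. By (b), $\rho$ is uniform and independent of $y^*=y-\rho(y)$.

Let $\mu_r$ be the law of the configuration of cubes sampled from $y^*+r$ according to (c). It depends continuously on $r$, and it is a version of the conditional law of $x$ given $\rho=r$. For almost every $r$, the measure $\mu_r$ is therefore Gibbs by (G2), and it satisfies $\sigma^n\mu_r=\mu_{r+n\cdot\alpha}$ by shift invariance. Both properties extend to all $r$ by continuity.

Since $\rho$ is a function of $x$, and $\ee(-\rho^j)S_0^j$ is a function of $y^*$, we have for almost every $r$
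\[
\int m_j(x_0)\,d\mu_r=\EE[S_0^j\mid\rho=r]=M_j\,\ee(r^j),\qquad\text{where }M_j=\EE[\ee(-\rho^j)S_0^j].
\]
The equality of the outer terms extends to all $r$ by continuity. Moreover,
\[
M_j=\EE[\ee(-\rho^j)\,m_j(x_0)]=\EE|\Phi_j|\geq1-\delta,
\]
by averaging over the boxes $B_R$. It follows that the measures $\mu_r$ are distinct, and that
\[
\int\dev(x_n,r+n\cdot\alpha)\,d\mu_r\leq k\delta\qquad\text{for all $r$ and $n$.}
\]
If $r+n\cdot\alpha\notin E$, then Markov's inequality with~\eqref{eq:delta} and~\eqref{eq:decode} gives $\mu_r(f(x_n)\neq s_{\alpha,r}(n))\leq\varepsilon/2$.
\end{proof}

\begin{remark}
The construction of the measures $\mu_r$ does not use the density of the orbits of the rotation. For $\alpha=0$ it gives a nearest-neighbor interaction on a finite alphabet with a continuous family of shift-invariant Gibbs measures, indexed by $\TT^k$, in which $m_j$ has mean $M_j\,\ee(r^j)$.
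\end{remark}

\section{Removing the weights}\label{sec:B}

Let $\alpha$ be Pythagorean, and keep the cubes $(\Tcal,a)$ of Section~\ref{sec:A}. Each $a(t)$ is the constant term of a real trigonometric polynomial with coefficients in $\QQ(\ii)$, so it is rational. Let $M$ be a common denominator of the weights.

A \define{labeled cube} consists of a cube $t\in\Tcal$, an \define{own label} $b\in\{1,\dots,Ma(t)\}$ and \define{received labels} $b_1,\dots,b_d\in\{1,\dots,M\}$. Its face $+i$ has color $(t^{+i},b)$ and its face $-i$ has color $(t^{-i},b_i)$. Distinct labeled cubes have distinct tuples of colors. They thus form a set $\widetilde\Tcal$ of Wang cubes, to which we give the weight $1$. Forgetting the labels defines a projection $\widetilde\Tcal\to\Tcal$, with which we compose $f$, $m_j$ and $\rho$. Let $\widetilde X$ be the Wang shift of $\widetilde\Tcal$.

\begin{lemma}\label{lem:labels}
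Let $\widetilde\beta<\infty$ and $e^\beta=(e^{\widetilde\beta}+M-1)/M$. The projection maps Gibbs measures of $\widetilde\Tcal$ at $\widetilde\beta$ to Gibbs measures of $(\Tcal,a)$ at $\beta$. This map has a continuous right inverse which commutes with the shift.
\end{lemma}

\begin{proof}
Group the own label at $n$ with the $d$ received labels which face it, at the sites $n+e_i$. Given the projected configuration $x$, different groups do not interact. The sum of the Boltzmann factors over the values of the group of $n$ is
\[
Ma(x_n)\prod_{i=1}^d
\begin{cases}
1+(M-1)e^{-\widetilde\beta}&\text{if }x_n^{+i}=x_{n+e_i}^{-i},\\
Me^{-\widetilde\beta}&\text{otherwise.}
\end{cases}
\]
Up to a constant, this is $a(x_n)$ times $e^{-\beta}$ for each mismatch of $x$ among the edges $\{n,n+e_i\}$.

For a finite set $V\subset\ZZd$, consider the variables $x|_V$ together with all groups whose factor involves $x|_V$. A measure on $\widetilde\Tcal^\ZZd$ is Gibbs if and only if, for every $V$, the conditional law of these variables given all the others is proportional to the Boltzmann weight. By the computation above, this law can be described in two steps. First $x|_V$ is drawn from the Gibbs distribution of $(\Tcal,a)$ at $\beta$. Then the groups are drawn independently, in proportion to their factors.

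It follows that the projection of a Gibbs measure is Gibbs. It also follows that we obtain a Gibbs measure of $\widetilde\Tcal$ by drawing $x$ from a Gibbs measure of $(\Tcal,a)$ and then drawing all groups independently. This is the required inverse.
\end{proof}

\begin{lemma}\label{lem:mme}
The projection $\mu$ of a measure of maximal entropy of $\widetilde X$ is admissible for $\beta=\infty$.
\end{lemma}

\begin{proof}
A point of $\widetilde X$ is determined by its projection and its own labels, and the own labels may be chosen freely. Hence
\[
h_{\rm top}(\widetilde X)\leq h(\mu)+\int\log\big(Ma(x_0)\big)\,d\mu.
\]
Let $Z_L^\circ$ be the sum of $\prod_na(x_n)$ over the patterns $x\in\Tcal^\Lambda$ without mismatches whose faces on the boundary of the box $\Lambda$ are blank. Such patterns can be juxtaposed freely, so $h_{\rm top}(\widetilde X)\geq\log M+L^{-d}\log Z_L^\circ$. Making the boundary faces blank affects $O(L^{d-1})$ cubes, so $Z_L\leq e^{O(L^{d-1})}Z_L^\circ$. Together these inequalities give
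\[
\log Z_L\leq L^d\Big(h(\mu)+\int\log a(x_0)\,d\mu\Big)+O(L^{d-1}).
\]
Let $\mu_L$ be the law under $\mu$ of the pattern $x|_\Lambda$ with its boundary faces made blank. It is carried by patterns without mismatches on the torus. It agrees with $\mu$ on $\Lambda^\circ$, so its entropy is at least $(L-2)^dh(\mu)$. Therefore
\[
H(\mu_L\,|\,\PP_L)\leq-(L-2)^dh(\mu)-\sum_{n\in\Lambda}\int\log a_n(x_n)\,d\mu_L+\log Z_L\leq O(L^{d-1}).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
In Lemma~\ref{lem:labels} we have $\beta\geq\beta_0$ for all large $\widetilde\beta$. Parts (i), (iii) and (iv) of Theorem~\ref{thm:A} thus pass from $(\Tcal,a)$ to $\widetilde\Tcal$, and (ii) follows from (i) as before.

For a measure of maximal entropy of $\widetilde X$, the conclusion of (iii) follows from Lemma~\ref{lem:mme} and Proposition~\ref{prop:bragg}. Almost all of its ergodic components have maximal entropy, so Lemmas~\ref{lem:mme} and~\ref{lem:Phi} give $|\Phi_j|\geq1-\delta$ almost surely. The proof of (i) now applies without change.

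It remains to prove strong irreducibility. Let $x,x'\in\widetilde X$, and let $U,U'\subset\ZZd$ be at $\ell^1$-distance at least $5$. Let $V$ and $V'$ be obtained from $U$ and $U'$ by adding all neighboring sites. Color the edges meeting $V$ as in the projection of $x$, color the edges meeting $V'$ as in the projection of $x'$, and make all other edges blank. No site is adjacent to both $V$ and $V'$. So every resulting cube is obtained from a cube of $\Tcal$ by making some faces blank, and thus belongs to $\Tcal$. Use the own labels of $x$ on $V$, those of $x'$ on $V'$ and the own label $1$ elsewhere, and let the received labels copy them. We get a point of $\widetilde X$ which agrees with $x$ on $U$ and with $x'$ on $U'$.
\end{proof}

\end{document}
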